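\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,bm,geometry,hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\bl}{\bm{\lambda}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{problem}[thm]{Open problem}

\title{Colored vertex models and Gaussian fluctuations of $k$-tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

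\begin{document}
\maketitle

\begin{abstract}
We consider $k$-tuples of lozenge or domino tilings of the plane, weighted by volume and coupled by the interaction of Corteel, Gitlin and Keating. For every $k\ge2$ and every $0<t<1$ we prove that the $k$ centered height functions converge to one and the same Gaussian field. This field is not conformally invariant: its stiffness depends on the position and is given by an explicit integral equation. We also find the limit shape and its arctic curve, and we prove a central limit theorem for a general class of LLT measures that includes the Plancherel case.
\end{abstract}

\section{Introduction}

A plane partition is a stack of cubes in the corner of a room, or equivalently a lozenge tiling of the plane. Its diagonal slices form a sequence $(\lambda^j)_{j\in\Z}$ of interlacing partitions, and its height function is $h(x,j)=\#\{i:\lambda^j_i-i\ge x\}$. If each plane partition has weight $e^{-\mathrm{volume}/N}$, the behavior for large $N$ is well understood.

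\begin{thm}[\cite{CK,OR,Ahn}]\label{thm:classical}
As $N\to\infty$, the function $N^{-1}h(N\xi,N\tau)$ converges to a deterministic limit shape. In the liquid region, $\sqrt\pi\,(h-\E h)$ converges to a pullback of the Gaussian free field with Dirichlet boundary conditions.
\end{thm}

Corteel, Gitlin and Keating \cite{CGK} superposed $k$ tilings, colored $1,\dots,k$, and gave a weight $t$ to each pair of coupled tiles. The resulting measures are LLT processes: they are built from the polynomials of \cite{LLT} in the way Schur processes are built from Schur polynomials. For $t=1$ the colors are independent, and for $t=0$ they can be merged into a single tiling. No such reduction is available for other $t$. The last open problem of \cite{CGK} asks for the limit shapes and fluctuations of LLT processes. Keating and Nicoletti \cite{KN} ask more specifically how the global height fluctuations of different colors are coupled.

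We answer these questions for volume-weighted $k$-tilings. Fix $k\ge2$ and $0<t<1$. There are three types $(\alpha,\beta)$, defined in Section \ref{sec:tilings}. Type $(1,0)$ consists of coupled plane partitions, whose exact enumeration was studied in \cite{GJK}. Type $(1,1)$ consists of coupled domino tilings. Type $(0,1)$ is equivalent to coupled plane partitions with parameter $1/t$. We write $h_a(x,j)$ for the height function of color $a$.

For functions on the circle put $\hat f(n)=\int f(\phi)e^{in\phi}\frac{d\phi}{2\pi}$, and let $*$ be convolution with respect to $\frac{d\phi}{2\pi}$. Define
\[
c_n=\sum_{l=0}^{k-1}t^{l|n|},\qquad \hat R(n)=1-\frac1{c_n},\qquad
V_r(\phi)=-\alpha\log|1-re^{i\phi}|^2+\beta\log|1+re^{i\phi}|^2 .
\]
The function $R$ is smooth and positive, with mean $1-1/k<1$. So the equations
\begin{align}
\sigma&=(V-\xi+R*\sigma)_+,\label{eq:sigma}\\
Z_\Lambda&=1+R*(\mathbf 1_{[-\Lambda,\Lambda]}Z_\Lambda)\label{eq:Z}
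\end{align}
have unique solutions, for any continuous $V$, any $\xi\in\R$ and any $\Lambda\in[0,\pi]$. For $\tau\ne0$, let $\sigma_{\xi,\tau}$ solve \eqref{eq:sigma} with $V=V_r$ and $r=e^{-|\tau|/2}$. It is positive on an arc $|\phi|<\Lambda(\xi,\tau)$ and zero elsewhere.

\begin{thm}\label{thm:shape}
For each color $a$ and each $\tau\neq0$,
\[
N^{-1}h_a(\lfloor N\xi\rfloor,\lfloor N\tau\rfloor)\longrightarrow \tfrac1k\,\hat\sigma_{\xi,\tau}(0)\qquad\text{in probability.}
\]
The liquid region of this limit shape, where $0<\Lambda<\pi$, is given by
\[
\frac1k\sum_{l=0}^{k-1}V_{t^lr}(\pi)<\xi<V_r(0),\qquad r=e^{-|\tau|/2}.
\]
\end{thm}

Put $Z(\Lambda)=Z_\Lambda(\Lambda)$. This function increases strictly from $Z(0)=1$ to $Z(\pi)=k$. Let $G$ be the Dirichlet Green function of the operator
\[
-\nabla\cdot Z(\Lambda)^{-2}\nabla\qquad\text{on the strip }\{(\Lambda,s)\}=(0,\pi)\times\R .
\]
Let $\Phi$ be the centered Gaussian field with covariance $G/\pi$, set to zero on the boundary of the strip. Our main result is the following.

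\begin{thm}\label{thm:main}
Jointly for all colors $a$ and any finite collection of test functions $f\in C_c^\infty(\R^2)$,
\[
\frac1{N^2}\sum_{x,j}f\Big(\frac xN,\frac jN\Big)\big(h_a(x,j)-\E h_a(x,j)\big)
\longrightarrow\frac1k\iint f(\xi,\tau)\,\Phi\Big(\Lambda(\xi,\tau),\frac\tau2\Big)\,d\xi\,d\tau
\]
in distribution, with the same field $\Phi$ for all $a$. The same holds for test functions on finitely many slices $\tau\ne0$. Moreover $\PP(|h_a(x,j)-h_b(x,j)|\ge w)\le Ce^{-cw}$, where $C,c>0$ depend only on $k$ and $t$.
\end{thm}

So the $k$ independent fields of the case $t=1$ collapse to a single field for every $t<1$, however weak the coupling. The strength of the logarithmic correlations of each color is $Z^2/k^2$ times that of a single tiling. This factor varies from $1/k^2$ on one side of the liquid region to $1$ on the other. Theorem \ref{thm:LLT} gives the corresponding central limit theorem for LLT measures.

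Gaussian free fields with varying stiffness were predicted for interacting integrable models in \cite{BD,GBDJ}. Convergence to a field of constant stiffness has been proved for weakly interacting dimers \cite{GMT} and for the six-vertex model \cite{DKLM,ADHLM}. For LLT processes, the closest asymptotic result that we know is \cite{ABW}, where the number of rows stays fixed and the limit involves GUE corners processes. We stress that our method needs a symmetry of each slice which the Aztec diamond lacks, so we prove nothing about that domain.

The proof rests on the Heisenberg algebra of Kashiwara, Miwa and Stern \cite{KMS}, and it borrows several other ideas. Moll \cite{Moll} used coherent states to study Jack measures. Equations \eqref{eq:sigma} and \eqref{eq:Z} have the form of the dressed energy and dressed charge equations of the Bethe ansatz \cite{KBI}, and our Hamiltonian in the Plancherel case is a correlated hopping chain of Bariev's type \cite{Bariev} in a linear potential. We do not assume the Bethe ansatz. Proposition \ref{prop:positive} is an elementary form of the string structure familiar from Hecke algebras \cite{HO}. Bounding a variance by a double commutator is classical \cite{HL}, the spectral filter of Section \ref{sec:average} is modeled on \cite{HK}, and Appendix \ref{ap:a} derives a Krein system \cite{Den}.

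Here is the plan of the paper.
\begin{itemize}
\item Section \ref{sec:tilings} defines the $k$-tilings.
\item Section \ref{sec:vertex} studies the rows of the vertex model as operators.
\item Section \ref{sec:shape} identifies each slice with an LLT measure and finds the limit of its mean height.
\item Section \ref{sec:lock} shows that the differences between colors are bounded and that they average out.
\item Section \ref{sec:gauss} proves the central limit theorems.
\item Section \ref{sec:open} lists open problems, and Appendix \ref{ap:a} treats the integral equations.
\end{itemize}

\section{Lozenge and domino $k$-tilings}\label{sec:tilings}

\subsection{Partitions}

A \textbf{Maya diagram} is a set $S\subset\Z$ that contains all sufficiently negative sites and no sufficiently positive site. Sites in $S$ are particles and the others are holes. The site $kx+a$, with $1\le a\le k$, has \textbf{column} $x$ and \textbf{color} $a$. We encode a $k$-tuple of partitions $\bl$ by
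\[
S=\{k(\lambda^{(a)}_i-i)+a:\ i\ge1,\ 1\le a\le k\}.
\]
Then $h_a(x)$ is the number of particles of color $a$ in the columns $\ge x$. We put $h=\sum_ah_a$.

We write $\bm\mu\preceq\bl$ if every $\lambda^{(a)}/\mu^{(a)}$ is a horizontal strip, and $\bm\mu\preceq'\bl$ if every $\lambda^{(a)}/\mu^{(a)}$ is a vertical strip.

\subsection{Sequences of partitions and $k$-tilings}

A \textbf{move} sends a particle from a site $m$ to the empty site $m+k$. Its \textbf{crossings} are the particles strictly between $m$ and $m+k$. If $\bm\mu\preceq\bl$, then $\bl$ is obtained from $\bm\mu$ by a unique sequence of moves with increasing $m$. If $\bm\mu\preceq'\bl$, the same holds with decreasing $m$. In both cases the step has weight $q^{\#\text{crossings}}$, where $q=\sqrt t$.

A \textbf{$k$-tiling} is a sequence $(\bl^j)_{j\in\Z}$ that is empty for large $|j|$, increases up to $j=0$, and then decreases. Consecutive terms are related by a step $\preceq$ in type $(1,0)$, and by a step $\preceq'$ in type $(0,1)$. In type $(1,1)$ they are related by one step of each kind through an intermediate tuple, and the two kinds alternate along the sequence. Each color is then a plane partition in the first two types, and a pyramid partition, which is a domino tiling \cite{BCC}, in the third. The probability of a $k$-tiling is proportional to
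\[
e^{-\sum_j|\bl^j|/N}\prod_{\text{steps}}q^{\#\text{crossings}} .
\]

\begin{remark}
This is the interaction of \cite{CGK}. In a given step, let $I$ count the crossings in which the moving particle has the smaller color, and $I'$ the others. In \cite[Sections 3 and 4]{CGK}, an increasing step (a white or purple row) has weight $t^{I}$, and a decreasing step (a normalized gray or pink row) has weight $t^{I'}$. Now $I-I'$ is the change in the number of pairs of particles with the smaller color on the right. So $I-I'$ has the same sum over the increasing steps as over the decreasing steps, and the total weight is $q^{\sum(I+I')}$.
\end{remark}

\begin{remark}
Reflect $\Z$ and exchange particles with holes. This swaps $\preceq$ with $\preceq'$ and turns $l$ crossings of a move into $k-1-l$. Hence our results also cover parameters $T=1/t>1$, provided the weight is multiplied by $T^{-(k-1)|\bl^0|}$.
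\end{remark}

\section{Colored vertex models}\label{sec:vertex}

Throughout, $Q=1/q$, $\eta=\log Q$ and $[n]=\sinh(n\eta)/\sinh\eta$.

\subsection{The row operators}

Let $\cF$ be the Hilbert space whose orthonormal basis consists of the Maya diagrams with as many particles in $\Z_{>0}$ as holes in $\Z_{\le0}$. Its vacuum is $\Omega=\Z_{\le0}$. Each basis vector is the diagram $\{\nu_i-i+1\}$ of an ordinary partition $\nu$, and we set $D=|\nu|/k$. On $k$-tuples, $D=|\bl|$.

Let $u_m$ perform the move from $m$ to $m+k$ with weight $q^{\#\text{crossings}}$, and give $0$ if the move is impossible. Then
\begin{equation}\label{eq:rel}
u_m^2=0,\qquad u_mu_l=u_lu_m\ \ (m-l>k),\qquad u_mu_l=q^2u_lu_m\ \ (0<m-l<k).
\end{equation}
The steps $\preceq$ and $\preceq'$ are given by
\[
\sH(y)=\cdots(1+yu_{m+1})(1+yu_m)\cdots,\qquad \sE(y)=\cdots(1+yu_m)(1+yu_{m+1})\cdots=\sH(-y)^{-1}.
\]
Write $\sH_n$ and $\sE_n$ for their coefficients. For $n\ge1$, define $B_{-n}$ by $\sH(y)=\exp\sum_ny^nB_{-n}/n$, and put $B_n=B_{-n}^*$.

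Let $o_m\in\{0,1\}$ be the occupation of site $m$. Let $\epsilon_m$ send a particle from $m+1$ to the empty site $m$. For $i\in\Z/k\Z$ and $v=-Q$, put
\[
w_i(\ell)=\sum_{m<\ell,\ m\equiv i}(o_m-o_{m+1}),\qquad e_i=\sum_{m\equiv i}v^{-w_i(m)}\epsilon_m .
\]

\begin{thm}[\cite{KMS,LLT}; see \cite{Lam1,Lam2} for these conventions]\label{thm:KMS}
For any $q>0$ and $n,n'\ne0$,
\[
[B_n,B_{n'}]=nc_n\delta_{n+n',0},\qquad [B_n,e_i]=0 .
\]
\end{thm}

Let $\cB$ be the closed span of the vectors $B_{-n_1}\cdots B_{-n_l}\Omega$, and let $\cF_0$ be the joint kernel of the $B_n$ with $n>0$. Then $\cF=\cF_0\otimes\cB$. The $B_n$ act on the second factor and the $e_i$ on the first. Also
\begin{equation}\label{eq:sugawara}
D=D_0+\sum_{n\ge1}\frac{B_{-n}B_n}{c_n},
\end{equation}
where $D_0\ge0$ is the restriction of $D$ to the first factor. By translation, the same holds for Maya diagrams of any charge.

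\begin{lem}\label{lem:local}
We have $B_{-n}=\sum_mB_{-n,m}$, where the $B_{-n,m}$ are translates of one operator. The operator $B_{-n,m}$ is a linear combination of products of $n$ moves inside the window $[m,m+kn]$.
\end{lem}

\begin{proof}
Since $1+yu_m=e^{yu_m}$, the Baker--Campbell--Hausdorff formula expresses $B_{-n}$ through nested commutators of $n$ of the $u_m$. By \eqref{eq:rel}, such a commutator vanishes if its sorted indices have a gap larger than $k$. Let $B_{-n,m}$ collect the terms with least index $m$.
\end{proof}

Put $B_{n,m}=B_{-n,m}^*$. These operators kill any configuration that is empty or full on the window.

\subsection{Finitely many particles or holes}

By Lemma \ref{lem:local}, the $B_n$ also act on configurations on $\Z$ with finitely many particles, or with finitely many holes.

\begin{prop}\label{prop:positive}
Let $W\ge0$ be a trigonometric polynomial.
\begin{enumerate}
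\item On configurations with $M$ particles, $\|B_n\|\le M$ and $\hat W(0)M+\sum_{n\ne0}\hat W(n)B_n\ge0$.
\item On configurations with $M$ holes, $\hat W(0)M/k-\sum_{n\ne0}\hat W(n)B_n/c_n\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider $M$ particles, at first with any $q>0$. The $\sE_n$ commute, as one sees by adding a distant sea of particles and using Theorem \ref{thm:KMS} and Lemma \ref{lem:local}. They vanish for $n>M$, and $\sE_M$ is the unitary shift by $k$. The operator $\sE_n$ moves a subset $S'\subset S$ of size $n$, and the number of crossings is
\[
\#\{(m,m')\in S'\times(S\setminus S'):0<m'-m<k\}.
\]
Moving the other $M-n$ particles afterwards gives the same number. Thus $\sE_n^*=\sE_M^{-1}\sE_{M-n}$, and the $\sE_n$ generate a commutative $C^*$-algebra. At each point of its spectrum,
\[
\sE(y)=\prod_{i=1}^M(1+yz_i),\qquad B_{-n}=\sum_iz_i^n,
\]
for a multiset $\{z_i\}$ that is invariant under $z\mapsto1/\bar z$.

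The matrix $\sH_n$ has at most $(n+1)^M$ nonzero entries in each row and column, each at most $\max(1,q)^{(k-1)n}$. This bounds its norm. Since $\sH(y)=\prod(1-yz_i)^{-1}$, we get $|z_i|\le\max(1,q)^{k-1}$. For $q<1$ the symmetry forces $|z_i|=1$, which proves part 1.

For part 2, reflect $\Z$ and regard the holes as particles. Then $u_m$ becomes $q^{k-1}$ times a move with parameter $Q$, and $\sH(y)$ becomes $\sE(q^{k-1}y)$ with parameter $Q$. So
\begin{equation}\label{eq:holes}
B_{-n}=-q^{(k-1)n}\sum_i(-z_i)^n ,
\end{equation}
where $\{z_i\}$ lies in the spectrum for $M$ particles with parameter $Q$. In particular $|z_i|\le Q^{k-1}$.

We claim that, with parameter $Q$, the coefficients of $X=\sH(y)\sE(-Q^2y)$ grow at most polynomially in norm. Let $X_m$ be this product restricted to the letters $u_l$ with $l\le m$. For any word $\omega$ in letters smaller than $m$ we have $u_m\omega u_m=0$, since site $m+k$ stays occupied. So
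\[
X_m=X_{m-1}+y\,(u_mX_{m-1}-Q^2X_{m-1}u_m).
\]
By induction, only words whose indices are pairwise at distance at least $k$ survive. Indeed, if such a word $\omega$ in $X_{m-1}$ has an index in $(m-k,m)$, then its other indices are less than $m-k$, and $u_m\omega=Q^2\omega u_m$ by \eqref{eq:rel}.

In a surviving word the intervals $(m,m+k)$ are disjoint and contain no endpoint of a move. So there are at most $M$ crossings in total. At most $M$ letters come from $\sE$. Each word therefore contributes at most $Q^{3M}$, and at most $2^M(n+1)^M$ words of length $n$ contribute to any row or column. This proves the claim.

It follows that $\prod_i(1-Q^2z_iy)/(1-z_iy)$ has no pole in $|y|<1$. Cancel the common elements of the multisets $\{Qz_i\}$ and $\{z_i/Q\}$. The remaining elements of the second one then have modulus at most $1/Q$. The map $z\mapsto1/\bar z$ exchanges the two multisets. So the remaining elements are $e^{s_l+i\phi_l}$ in the first and $e^{-s_l+i\phi_l}$ in the second, with $0<s_l\le k\eta$. Taking power sums and products gives
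\[
\sinh(n\eta)\sum_iz_i^n=\sum_l\sinh(ns_l)e^{in\phi_l},\qquad M\eta=\sum_ls_l .
\]
Since $c_n=q^{(k-1)n}\sinh(kn\eta)/\sinh(n\eta)$, equation \eqref{eq:holes} becomes
\[
-\frac{B_{-n}}{c_n}=\sum_l\frac{\sinh(ns_l)}{\sinh(nk\eta)}(-e^{i\phi_l})^n,\qquad \frac Mk=\sum_l\frac{s_l}{k\eta}.
\]
By Lemma \ref{lem:R}, these are the Fourier coefficients of a positive measure.
\end{proof}

\begin{cor}\label{cor:norm}
$\|B_{\pm n,m}\|\le2(kn+1)$.
\end{cor}

\begin{proof}
For an interval $I$, define $B^I_{-n}$ using only the moves inside $I$. Particles only move to the right, so $B^I_{-n}$ is the compression of $B_{-n}$ to the finite configurations contained in $I$. Thus $\|B^I_{-n}\|\le|I|$. Finally, $B_{-n,m}=B_{-n}^{[m,m+kn]}-B_{-n}^{[m+1,m+kn]}$.
\end{proof}

\subsection{Highest weight vectors}

Fix $i$. Call a pair of sites $(m,m+1)$ with $m\equiv i$ active if it holds exactly one particle. Its weight is $o_m-o_{m+1}=\pm1$. Fix everything except the states of the active pairs. Then $e_i$ is the raising operator $e$ of $U_v(\mathfrak{sl}_2)$ on a tensor power of the two-dimensional representation, and $e^*=v^{1-w}f$ on vectors of weight $w$. Such a tensor power is therefore an orthogonal sum of irreducibles $L_J$, with weights $-J,-J+2,\dots,J$. For $\vartheta\in L_J$ of weight $w$, the usual formula for $fe$ gives
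\begin{equation}\label{eq:enorm}
\|e\vartheta\|^2=Q^{-w-1}\big[\tfrac{J-w}2\big]\big[\tfrac{J+w}2+1\big]\,\|\vartheta\|^2 .
\end{equation}
Splitting the pairs into those with $m<\ell$ and those with $m\ge\ell$ gives
\begin{equation}\label{eq:coproduct}
e_i=e_i^{<\ell}+v^{-w_i(\ell)}e_i^{\ge\ell},
\end{equation}
where $e_i^{<\ell}$ and $e_i^{\ge\ell}$ are the raising operators of the two groups.

The next lemma is in \cite{KMS} for generic $q$. We include a proof because our $q$ is a given number.

\begin{lem}\label{lem:kernel}
The joint kernel of the $e_i$ in $\cF$ is $\cB$.
\end{lem}

\begin{proof}
The kernel contains $\cB$, and both spaces are graded by $D$. Order diagrams by the largest site at which they differ, the larger diagram being the one with a particle there. Let $S$ be the largest diagram occurring in a homogeneous vector $\vartheta$ of the kernel. It is enough to show that all parts of the partition of $S$ are divisible by $k$. Indeed, the dimension of the kernel in degree $d$ is then at most the number of partitions of $d$, which is the dimension of $\cB$ in that degree.

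Fix $\ell$ and $i\not\equiv\ell$. Let $\vartheta'$ be the part of $\vartheta$ that agrees with $S$ on the sites $>\ell$. The operator $e_i^{\ge\ell}$ lowers diagrams, so \eqref{eq:coproduct} and the maximality of $S$ give $e_i^{<\ell}\vartheta'=0$. By \eqref{eq:enorm}, $w_i(\ell)\ge0$ on $S$. In other words, among the holes of $S$ at sites $\le\ell$, residue $i+1$ occurs at least as often as residue $i$. Letting $i$ vary, we see that the residue of $\ell$ is a most frequent one.

Suppose that all residues are equally frequent up to $\ell_0$, and that $\ell_0+1$ is a hole. Applying the above to $\ell=\ell_0+2,\dots,\ell_0+k$ shows that these sites are holes too. So the holes come in blocks of $k$ consecutive sites, and all parts are divisible by $k$.
\end{proof}

\section{$k$-tilings and LLT measures}\label{sec:shape}

\subsection{LLT measures}

For a real, exponentially decaying sequence $p=(p_n)_{n\ge1}$, define a unitary operator and a unit vector by
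\[
U(p)=\exp\sum_{n\ge1}\frac{p_n}n(B_{-n}-B_n),\qquad \psi_p=U(p)\Omega\ \propto\ \exp\Big(\sum_{n\ge1}\frac{p_n}nB_{-n}\Big)\Omega .
\]
The coefficient $\psi_p(\bl)$ is proportional to the spin LLT polynomial of $\bl$ evaluated at the power sums $p_n$. We call $\psi_p(\bl)^2$ the \textbf{LLT measure} with parameter $p$. The choice $p=(N,0,0,\dots)$ gives the Poissonized LLT Plancherel measure.

We drop $p$ from the notation and write $\ip{A}=\ip{\psi,A\psi}$. Inner products are linear in the second argument. By Theorem \ref{thm:KMS} and \eqref{eq:sugawara},
\[
B_n\psi=c_np_n\psi\ \ (n\ge1),\qquad e_i\psi=0,\qquad \ip D=\sum_nc_np_n^2 ,
\]
and
\begin{equation}\label{eq:H}
\cH:=UDU^*=D-\sum_{n\ge1}p_n(B_n+B_{-n})+\sum_{n\ge1}c_np_n^2 .
\end{equation}
Thus $\cH$ has kernel $\mathbb C\psi$, and the rest of its spectrum lies in $[1/k,\infty)$. The variable $D$ has exponential tails under $\psi$, which justifies the commutator computations below. The sum in \eqref{eq:H} is bounded relative to $D^{1/2}$, so finite combinations of diagrams form a core for $\cH$.

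A family $p=p(N)$ is \textbf{regular with potential $V$} if, for some $\kappa<1$,
\[
|p_n|\le CN\kappa^n\qquad\text{and}\qquad p_n/N\to\hat V(n)\quad(n\ge1),
\]
where $V$ is real and even with $\hat V(0)=0$. We then write $\sigma_\xi$ for the solution of \eqref{eq:sigma}.

\subsection{Relating slices and LLT measures}

Put $\zeta=e^{-1/N}$ and $\gamma_n=\alpha+(-1)^{n-1}\beta$.

\begin{prop}\label{prop:slices}
The slice $\bl^j$ has the LLT measure with parameter
\[
p^j_n=\gamma_n\,\frac{\zeta^{n(|j|+1)/2}}{1-\zeta^n}.
\]
Let $\psi^j=\psi_{p^j}$, and define a contraction $\sK_j$ on the closed span of the $k$-tuples by $\sK_j(f\psi^j)=\E[f(\bl^j)\mid\bl^{j+1}]\,\psi^{j+1}$. Then $U(p^{j+1})^*\sK_jU(p^j)=\zeta^{D/2}$ on $\cB$.
\end{prop}

\begin{proof}
Let $\Gamma(y)=\sH(y)^\alpha\sE(y)^\beta=\exp\sum\gamma_ny^nB_{-n}/n$. The transfer matrix $\mathcal T_j$ from slice $j$ to slice $j+1$ is $\zeta^{D/2}\Gamma(1)\zeta^{D/2}$ for $j<0$, and its adjoint for $j\ge0$. Summing over everything to the left of slice $j$ gives a vector $\Psi_j$. For $j\le0$ it is $\Psi=\prod_{i\ge0}\Gamma(\zeta^{i+1/2})\Omega$. For $j\ge0$ it is proportional to $\zeta^{jD}\Psi$, because $\Gamma(y)^*$ acts on these vectors by scalars. By symmetry, summing to the right gives $\Psi_{-j}$. So the law of $\bl^j$ is proportional to the square of $\zeta^{|j|D/2}\Psi$, which is the first claim.

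We have $\Psi_j\propto\zeta^{jD/2}\psi^j$, so $\sK_j\propto\zeta^{-(j+1)D/2}\mathcal T_j\zeta^{jD/2}$. This is $\Gamma(\zeta^{|j|/2})\zeta^{D/2}$ for $j<0$ and $\Gamma(\zeta^{j/2})^*\zeta^{D/2}$ for $j\ge0$. Let $d$ be real and finitely supported, and put $d'_n=\zeta^{n/2}d_n$. In both cases $\sK_j\psi_{p^j+d}\propto\psi_{p^{j+1}+d'}$. Hence $U(p^{j+1})^*\sK_jU(p^j)$ and $\zeta^{D/2}$ both send $\psi_d$ to a multiple of $\psi_{d'}$. Both preserve the inner product with $\Omega$, so the multiples agree. The vectors $\psi_d$ span a dense subspace of $\cB$.
\end{proof}

For $j=\lfloor N\tau\rfloor$ with $\tau\ne0$, the family $p^j$ is regular with potential $V_r$, where $r=e^{-|\tau|/2}$.

\subsection{The limit shape}

\begin{prop}\label{prop:mean}
For a regular family, $x=\lfloor N\xi\rfloor$ and $n\ge1$,
\[
\frac1N\ip{h(x)}\to\hat\sigma_\xi(0),\qquad \frac1N\sum_{m>kx}\ip{B_{n,m}}\to\hat\sigma_\xi(n).
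\]
The left-hand sides are bounded locally uniformly in $\xi$.
\end{prop}

\begin{proof}
Put $\ell=kx$, and split $\Z$ into the left half $m\le\ell$ and the right half $m>\ell$. For $n\ne0$, let $B_n^+$ and $B_n^-$ be the sums of the $B_{n,m}$ with window in the right and in the left half. Let $B_0^+$ be the number of particles on the right, and $-B_0^-$ the number of holes on the left. Then $B_n=B_n^++B_n^-+O(1)$ for fixed $n\ne0$, and $B_0^++B_0^-=-\ell$.

We have $|B_0^\pm|\le k|x|+k\sqrt D$ on $k$-tuples, and $|\ip{B_n^\pm}|\le C_n|\ip{B_0^\pm}|$. This gives the boundedness. Pass to a subsequence along which $\ip{B_n^+}/N\to s_n$ and $-\ip{B_n^-}/N\to s'_n$ for all $n\in\Z$. These sequences are real and even, and
\begin{equation}\label{eq:diff}
s_n-s_n'=c_n\,\widehat{(V-\xi)}(n).
\end{equation}

Take the reduced density matrix of $\psi$ on the right half. It commutes with $B_0^+$. Extend it to $\Z$ by making the left half either empty or full. In both cases the expectation of $B_n$, $n\ne0$, is $\ip{B_n^+}+O(1)$. The same applies to the left half. We use all four extensions.

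The right half with an empty left half has finitely many particles. The left half with a full right half has finitely many holes. By Proposition \ref{prop:positive}, the sequences $(s_n)$ and $(s_n'/c_n)$ are therefore positive definite.

The other two extensions are mixtures of Maya diagrams. On Maya diagrams of any charge,
\[
\mathcal E:=\frac1k\sum_{m\in S\triangle(-\infty,\ell]}\big|m-\ell-\tfrac12\big|=D+\frac{(B_0^++B_0^-)^2}{2k}.
\]
Write $\mathcal E=\mathcal E^++\mathcal E^-$ according to the two halves. Apply \eqref{eq:sugawara} and the Cauchy--Schwarz inequality in these two extensions. Since $c_0=k$, we get
\[
\liminf\frac{\ip{\mathcal E^+}}{N^2}\ge\frac12\sum_{n\in\Z}\frac{s_n^2}{c_n},\qquad
\liminf\frac{\ip{\mathcal E^-}}{N^2}\ge\frac12\sum_{n\in\Z}\frac{s_n'^2}{c_n}.
\]
On the other hand, the formula for $\ip D$ and \eqref{eq:diff} give
\[
\frac{\ip{\mathcal E}}{N^2}\to\frac{k\xi^2}2+\sum_{n\ge1}c_n\hat V(n)^2=\frac12\sum_{n\in\Z}\frac{(s_n-s'_n)^2}{c_n}.
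\]
Hence $s,s'\in\ell^2$ and $\sum_ns_ns_n'/c_n\le0$.

Let $\sigma$ and $\sigma'$ be the functions with Fourier coefficients $s_n$ and $s'_n/c_n$. They are nonnegative and $\int\sigma\sigma'\le0$, so $\sigma\sigma'=0$. Equation \eqref{eq:diff} says that $\sigma-\sigma'=V-\xi+R*\sigma$. So $\sigma$ solves \eqref{eq:sigma}, which has a unique solution in $L^2$.
\end{proof}

\section{The differences between colors}\label{sec:lock}

\subsection{Exponential tails}

\begin{lem}\label{lem:lock}
There are $C,c>0$, depending only on $k$ and $t$, such that for every LLT measure and all $i,\ell,w$,
\[
\PP(|w_i(\ell)|\ge w)\le Ce^{-cw},\qquad \|e_i^{<\ell}\psi\|\le C .
\]
\end{lem}

Since $h_{a+1}(x)-h_a(x)=w_a(kx)$ for $1\le a<k$, this proves the last statement of Theorem \ref{thm:main}.

\begin{proof}
On $k$-tuples the total weight $w_i(+\infty)$ is $\delta=\mathbf 1_{i=0}$. Decompose $\psi$ orthogonally into components in spaces $L_J\otimes L_{J'}$, where the two factors come from the pairs with $m<\ell$ and $m\ge\ell$. Each component is a highest weight vector of weight $\delta$, so $|J-J'|=\delta$. In one component, let $\pi_w$ be the squared norm of the part with $w_i(\ell)=w$. From $e_i\psi=0$, \eqref{eq:coproduct} and \eqref{eq:enorm},
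\[
\pi_{w+2}\,\big[\tfrac{J'+\delta-w}2\big]\big[\tfrac{J'-\delta+w}2+1\big]=Q^{2+\delta}\,\pi_w\,\big[\tfrac{J-w}2\big]\big[\tfrac{J+w}2+1\big]\qquad(-J\le w<J).
\]
So $\pi_w$ is proportional to
\[
Q^w\ \ (J'=J),\qquad Q^{3w/2}\big[\tfrac{J-w}2+1\big]\ \ (J'=J+1),\qquad Q^{3w/2}\big[\tfrac{J+w}2\big]\ \ (J'=J-1).
\]
For $n\ge1$ we have $Q^{n-1}\le[n]\le Q^{n-1}/(1-t)$. In all three cases this gives
\begin{equation}\label{eq:pi}
\pi_w\le CQ^{w-J}\pi_J .
\end{equation}
The weight $-w\le0$ occurs only when $J\ge w$. Summing \eqref{eq:pi} over the components gives $\PP(w_i(\ell)=-w)\le Ct^w$. Thus every $w_i(\ell)$ has an exponential lower tail. Since $\sum_iw_i(\ell)=1-o_\ell\in\{0,1\}$, each also has an exponential upper tail.

Finally, by \eqref{eq:enorm} and \eqref{eq:pi}, a component contributes at most $C\sum_wQ^{J-w}\pi_w\le C(J+1)\pi_J$ to $\|e_i^{<\ell}\psi\|^2$. The total is at most $C\,\E(|w_i(\ell)|+1)$.
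\end{proof}

\subsection{Self-averaging}\label{sec:average}

Lemma \ref{lem:lock} does not yet show that the colors have the same fluctuations, because the fluctuations in Theorem \ref{thm:main} are themselves of order one. We now prove that bounded observables average out.

Fix a regular family and a real $g\in C_c^\infty(\R)$. Let
\[
A=\frac1N\sum_xg(x/N)\,O_x ,
\]
where $O_x$ is of one of two kinds.
\begin{itemize}
\item[(H)] $O_x$ is a fixed real linear combination of the $h_a(x)$.
\item[(L)] $O_x$ is the translate by $kx$ of a fixed self-adjoint operator that acts on finitely many sites and preserves the number of particles.
\end{itemize}
Write $\Var A=\|(A-\ip A)\psi\|^2$.

\begin{lem}\label{lem:energy}
We have $\|[A,[A,B_{\pm n}]]\|\le Cn^6/N$ and $\Var A\le k\ip{A\psi,\cH A\psi}\le C$.
\end{lem}

\begin{proof}
The commutator $[O_x,B_{\pm n,m}]$ vanishes for all but $O(n)$ values of $x$. It is supported within bounded distance of the window, and it has norm $O(n^2)$ by Corollary \ref{cor:norm}. Repeating this argument gives $\|[A,[A,B_{\pm n,m}]]\|\le Cn^5/N^2$. Only $O(N+n)$ values of $m$ contribute, which proves the first bound. Similarly $\|[A,[A,D]]\|\le C/N$. Now use \eqref{eq:H}, the identity $2\ip{A\psi,\cH A\psi}=\ip{[A,[\cH,A]]}$, and the spectral gap of $\cH$.
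\end{proof}

\begin{prop}\label{prop:average}
If $\|O_x\psi\|$ is bounded uniformly in $x$ and $N$, then $\Var A\to0$. This applies to every $O_x$ of kind (L), and to $O_x=h_a(x)-h_b(x)$.
\end{prop}

\begin{proof}
For an operator $O$ put $O(s)=e^{is\cH/N}Oe^{-is\cH/N}$. We use the Lieb--Robinson bound \cite[Section 3]{NSY}. It states that, for a Hamiltonian on a finite chain with arbitrary one-site terms and exponentially decaying interactions, operators $O,O'$ supported on $I,I'$ satisfy
\[
\|[O(s),O']\|\le C|I|\,\|O\|\,\|O'\|\,e^{C|s|-c\,\mathrm{dist}(I,I')}.
\]
By Corollary \ref{cor:norm} it applies to $\cH/N$ with the interactions truncated to a finite interval, with constants independent of $N$ and of the interval. We deduce
\begin{equation}\label{eq:LR}
|\ip{[O_x(s),O_{x'}]}|\le C\min\big(1,e^{C|s|-c|x-x'|}\big).
\end{equation}
The bound by a constant follows from the hypothesis. The exponential bound is immediate for kind (L). For kind (H) and $x\le x'$, write $O_x(s)=O_x+\int_0^s\mathsf J(s')\,ds'$ with $\mathsf J=i[\cH/N,O_x]$. The operator $\mathsf J$ is a sum of terms supported on windows that contain $kx$, with norms exponentially small in the length of the window. The operator $O_{x'}$ commutes with $O_x$ and is a sum of one-site operators on the sites $>kx'$. Summing the Lieb--Robinson bound over these terms gives \eqref{eq:LR}; the case $x>x'$ follows by symmetry. The truncation can be removed because the truncated Hamiltonians converge on a core, so their unitary groups converge strongly.

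For $T\ge1$ let
\[
f_T(\omega)=\omega e^{-T^2\omega^2}=\int\kappa_T(s)\sin(s\omega)\,ds,\qquad \kappa_T(s)=\frac{s\,e^{-s^2/4T^2}}{4\sqrt\pi\,T^3},
\]
and define the positive semidefinite matrix
\[
M_{xx'}=\operatorname{Re}\ip{O_x\psi,f_T(\cH/N)O_{x'}\psi}=\frac i2\int\kappa_T(s)\ip{[O_x(s),O_{x'}]}\,ds .
\]
Put $d=|x-x'|$ and split the integral where $|s|$ is a small multiple of $d$. By \eqref{eq:LR}, $|M_{xx'}|\le CT^{-1}(e^{-cd}+e^{-cd^2/T^2})$. Hence for $L\ge1$ the sum of $|M_{xx'}|$ over all $x'$ with $d>LT$ is at most $Ce^{-cL}$. For $d\le LT$ we use $2|M_{xx'}|\le M_{xx}+M_{x'x'}$.

The nonzero spectrum of $\cH/N$ lies above $1/(kN)$, and there we have $1\le ekNf_T(\omega)+T\omega$. Together with Lemma \ref{lem:energy}, this gives
\begin{align*}
\Var A&\le ekN\ip{A\psi,f_T(\cH/N)A\psi}+\frac TN\ip{A\psi,\cH A\psi}\\
&\le\frac{CL}N\sum_xg(x/N)^2\,TM_{xx}+Ce^{-cL}+\frac{CT}N .
\end{align*}
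The sum of $Tf_T(\omega)$ over $T=1,2,4,\dots$ is bounded uniformly in $\omega\ge0$. So the sum of $TM_{xx}$ over these $T$ is at most $C\|O_x\psi\|^2\le C$. Averaging the last display over the powers of two $T\le\sqrt N$ gives
\[
\Var A\le\frac{CL}{\log N}+Ce^{-cL}+\frac C{\sqrt N}.
\]
Let $N\to\infty$ and then $L\to\infty$.
\end{proof}

\section{Gaussian fluctuations}\label{sec:gauss}

\subsection{One slice}

Fix a regular family and a real $g\in C_c^\infty(\R)$. Put
\[
F=\frac1N\sum_xg(x/N)h(x),\qquad \sF=U^*(F-\ip F)U,\qquad \chi_n=n\int g'(\xi)\,\hat\sigma_\xi(n)\,d\xi .
\]

\begin{prop}\label{prop:weyl}
The sum $\varsigma^2=\sum_{n\ge1}\chi_n^2/(nc_n)$ is finite. Let $\sX=\sum_{n\ge1}\frac{\chi_n}{nc_n}(B_n+B_{-n})$. Then $e^{is\sF}\vartheta\to e^{is\sX}\vartheta$ in norm, for all $s\in\R$ and $\vartheta\in\cB$.
\end{prop}

\begin{proof}
\emph{Step 1: the action of $B_n$.} A move from column $x-1$ to column $x$ raises $F$ by $g(x/N)/N$. So for fixed $n\ge1$, Lemma \ref{lem:local} gives
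\[
[B_n,F]=\frac nN\sum_xg(x/N)\sum_{a=1}^kB_{n,kx+a}+O(1/N)
\]
in operator norm. By summation by parts and Proposition \ref{prop:mean}, $\ip{[B_n,F]}\to\chi_n$. Proposition \ref{prop:average}, applied to the real and imaginary parts of the sum, gives
\begin{equation}\label{eq:step1}
\|[B_n,F]\psi-\chi_n\psi\|\to0 .
\end{equation}
As $U^*B_nU=B_n+c_np_n$, this says that $B_n\sF\Omega\to\chi_n\Omega$.

\emph{Step 2: the action of $e_i$.} For $i\ne0$, the operator $e_i$ keeps particles in their columns, so it commutes with $F$. The term of $e_0$ with $m=kx$ is $e_0^{<k(x+1)}-e_0^{<kx}$, and it lowers $F$ by $g(x/N)/N$. Summing by parts and using Lemma \ref{lem:lock},
\[
\|e_0F\psi\|=\|[e_0,F]\psi\|\le\frac1N\sum_x\Big|g\Big(\frac xN\Big)-g\Big(\frac{x-1}N\Big)\Big|\,\|e_0^{<kx}\psi\|\le\frac CN .
\]
The operators $e_i$ and $U$ act on different tensor factors. Hence $e_i\sF\Omega\to0$ for all $i$.

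\emph{Step 3: the limit of $\sF\Omega$.} By Lemma \ref{lem:energy}, $\|\sF\Omega\|$ and $\ip{\sF\Omega,D\sF\Omega}$ are bounded. The spectrum of $D$ is discrete with finite multiplicities, so the vectors $\sF\Omega$ are precompact. By Step 2 and Lemma \ref{lem:kernel}, any limit point lies in $\cB$. It is orthogonal to $\Omega$, and $B_n$ maps it to $\chi_n\Omega$. These properties determine it. Thus $\varsigma<\infty$ and
\begin{equation}\label{eq:step3}
\sF\Omega\longrightarrow\sum_{n\ge1}\frac{\chi_n}{nc_n}B_{-n}\Omega .
\end{equation}

\emph{Step 4: the case $\vartheta=\Omega$.} By Lemma \ref{lem:energy}, $e^{-isF}B_ne^{isF}=B_n+is[B_n,F]+O(1/N)$. With \eqref{eq:step1} this gives
\begin{equation}\label{eq:step4}
B_ne^{is\sF}\Omega=is\chi_n\,e^{is\sF}\Omega+o(1),
\end{equation}
locally uniformly in $s$. Let $\theta(s)=\ip{\Omega,e^{is\sF}\Omega}$. Truncating the sum in \eqref{eq:step3} and using \eqref{eq:step4}, we get
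\[
\theta'(s)=i\ip{\sF\Omega,e^{is\sF}\Omega}=-s\varsigma^2\theta(s)+o(1).
\]
So $\theta(s)\to e^{-s^2\varsigma^2/2}$. Together with \eqref{eq:step4}, this determines the limit of the inner product of $e^{is\sF}\Omega$ with every vector $B_{-n_1}\cdots B_{-n_l}\Omega$. The vector $e^{is\sX}\Omega\in\cB$ has the same inner products. It has norm one, as does $e^{is\sF}\Omega$, so the convergence holds in norm.

\emph{Step 5: general $\vartheta$.} By density it is enough to take $\vartheta=U(d)\Omega$ with $d$ real and finitely supported. For $0\le y\le1$ the family $p+yd$ is regular with the same potential. By Step 1,
\[
\frac{d}{dy}\ip F_{p+yd}=2\sum_n\frac{d_n}n\ip{[B_n,F]}_{p+yd}\longrightarrow\Delta:=2\sum_n\frac{d_n\chi_n}n ,
\]
and the left side is bounded. So $U(d)^*\sF U(d)$ is the operator $\sF$ of the family $p+d$, plus the scalar $\Delta+o(1)$. Also $U(d)^*\sX U(d)=\sX+\Delta$. Now apply Step 4 to $p+d$.
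\end{proof}

Suppose that $V$ is strictly decreasing on $[0,\pi]$. Lemma \ref{lem:sigma} then defines $\Lambda(\xi)$ and gives
\begin{equation}\label{eq:chi}
\chi_n=n\int g(\xi)\varphi_n(\Lambda(\xi))\,d\xi,\qquad\text{where}\quad \varphi_n(\Lambda)=\int_{-\Lambda}^\Lambda Z_\Lambda(\phi)\cos(n\phi)\frac{d\phi}{2\pi}.
\end{equation}

\begin{thm}\label{thm:LLT}
Consider a regular family of LLT measures. The $k$ variables
\[
\frac1N\sum_xg(x/N)\big(h_a(x)-\E h_a(x)\big),\qquad 1\le a\le k,
\]
converge jointly to a single centered Gaussian variable of variance $\varsigma^2/k^2$. If $V$ is strictly decreasing on $[0,\pi]$, this variable has the law of $\frac1k\int g(\xi)\Phi(\Lambda(\xi),0)\,d\xi$. This includes the LLT Plancherel measure, where $V=2\cos\phi$ and the liquid interval is $-\frac2k\sum_{l<k}t^l<\xi<2$.
\end{thm}

\begin{proof}
We have $h_a=\frac1kh+\frac1k\sum_b(h_a-h_b)$. Apply Proposition \ref{prop:weyl} to the first term and Proposition \ref{prop:average} to the second. The remaining claims follow from \eqref{eq:chi} and Lemmas \ref{lem:sigma} and \ref{lem:green}.
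\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
Proposition \ref{prop:mean} gives the limit of $\E h/N$. Smooth averages of $h$ have bounded variance by Lemma \ref{lem:energy}, and $h$ is $k$-Lipschitz in $x$. So $h/N$ converges in probability. By Lemma \ref{lem:lock}, $h_a-h/k$ is tight. The potential $V_r$ is strictly decreasing on $[0,\pi]$, and Lemma \ref{lem:sigma} gives the liquid region.
\end{proof}

\subsection{Several slices}

The potential is singular on the central slice. We therefore need a variance bound that is uniform in $j$.

\begin{lem}\label{lem:center}
For every $j$, every color $a$ and every bounded $g$ with compact support, the variable $A=\frac1N\sum_xg(x/N)h_a(x,j)$ satisfies
\[
\Var A\le C\|g\|_\infty^2\Big(\frac{|j|+1}N\Big)^{-3/2}.
\]
\end{lem}

\begin{proof}
Assume $\|g\|_\infty=1$, and put $\delta=(|j|+1)/(4N)$. By Proposition \ref{prop:slices}, $|p_n|\le CNe^{-n\delta}/n$. In particular $\ip D\le CN^2$. For $M=1,2,4,\dots$ let
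\[
\theta_M(s)=\sum_{M\le n<2M}p_n\ip{e^{isA}\psi,(B_n+B_{-n})e^{isA}\psi}.
\]
The operator $e^{isA}$ commutes with $D$. By \eqref{eq:sugawara} and the Cauchy--Schwarz inequality, $|\theta_M(s)|\le CN^2M^{-1/2}e^{-M\delta}$ for real $s$. Each move changes $A$ by at most $1/N$, so $\theta_M$ has exponential type at most $2M/N$. Bernstein's inequality gives $|\theta_M''(0)|\le CM^{3/2}e^{-M\delta}$. By \eqref{eq:H},
\[
\frac2k\Var A\le2\ip{A\psi,\cH A\psi}=-\sum_M\theta_M''(0)\le C\delta^{-3/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take nonzero $\tau_1<\dots<\tau_n$, slices $j_l=\lfloor N\tau_l\rfloor$ and test functions $g_l$. Define $F_l,\sF_l,\sX_l$ on slice $j_l$ as above. By the Markov property,
\[
\E\prod_le^{i(F_l-\E F_l)}=\ip{\Omega,\ e^{i\sF_n}\tilde\sK_{n-1}\cdots\tilde\sK_1e^{i\sF_1}\Omega},
\]
where $\tilde\sK_l=U(p^{j_{l+1}})^*\sK_{j_{l+1}-1}\cdots\sK_{j_l}U(p^{j_l})$. These operators are contractions. By Proposition \ref{prop:slices} they converge strongly on $\cB$ to $e^{-(\tau_{l+1}-\tau_l)D/2}$. All the limiting operators preserve $\cB$, so Proposition \ref{prop:weyl} shows that the expectation converges to
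\[
\ip{\Omega,\ e^{i\sX_n}e^{-(\tau_n-\tau_{n-1})D/2}\cdots e^{-(\tau_2-\tau_1)D/2}e^{i\sX_1}\Omega}.
\]
By the Heisenberg relations, this is the characteristic function of a centered Gaussian vector with covariance
\[
\sum_{m\ge1}\frac{\chi_m(g_l)\,\chi_m(g_{l'})}{mc_m}\,e^{-m|\tau_l-\tau_{l'}|/2}.
\]
By \eqref{eq:chi} and Lemma \ref{lem:green}, this is the covariance of the variables $\int g_l(\xi)\Phi(\Lambda(\xi,\tau_l),\tau_l/2)\,d\xi$. Proposition \ref{prop:average} lets us replace $h/k$ by any $h_a$. This proves the theorem for test functions on slices.

Now let $f\in C_c^\infty(\R^2)$. The left side of the theorem is $\int Y_N(\tau)\,d\tau$, where $Y_N(\tau)$ is the centered height on slice $j=\lfloor N\tau\rfloor$ tested against $f(\cdot,j/N)$. By Lemma \ref{lem:center}, $\|Y_N(\tau)\|_{L^2}\le C|\tau|^{-3/4}$, and replacing $f(\cdot,j/N)$ by $f(\cdot,\tau)$ has a negligible effect. The range $|\tau|<\delta$ contributes at most $C\delta^{1/4}$ in $L^2$. On the remaining bounded range, approximate the integral by an average over $n$ independent uniform values of $\tau$. The $L^2$ error is at most $C_\delta/\sqrt n$, uniformly in $N$. The same bounds hold for the limiting field, by Fatou's lemma. The result follows from the case of finitely many slices, on letting $N\to\infty$, then $n\to\infty$, and then $\delta\to0$.
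\end{proof}

\section{Conclusion and open questions}\label{sec:open}

The argument shows that the fluctuations of the total height lie asymptotically in the span of the Heisenberg modes, while the color degrees of freedom do not contribute. Three questions remain open.

\begin{problem}
Prove the analogue of Theorem \ref{thm:main} for the $k$-tilings of the Aztec diamond and of the hexagon in \cite{CGK}. There the vectors on the two sides of a slice do not agree up to scaling, so the law of a slice is not of the form $\psi_p^2$. The self-adjoint operator $\cH$ is then unavailable.
\end{problem}

\begin{problem}
Let $t\to1$ as $N\to\infty$. Find the scale at which one limiting field turns into $k$ independent ones, and describe the transition.
\end{problem}

\begin{problem}
Determine the local statistics in the liquid region, and the rate at which the differences $h_a-h_b$ decorrelate.
\end{problem}

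\appendix

\section{Appendix: The integral equations}\label{ap:a}

Call a function on the circle unimodal if it is continuous, even, and nonincreasing on $[0,\pi]$.

\begin{lem}\label{lem:R}
For $0<s\le L$, the numbers $\sinh(ns)/\sinh(nL)$, with value $s/L$ at $n=0$, are the Fourier coefficients of a positive measure. The function $R$ is smooth and positive, and convolution with $R$ preserves unimodal functions.
\end{lem}

\begin{proof}
Let $u$ be harmonic on the cylinder of height $L$, with boundary values $0$ at the bottom and $f$ at the top. The given multiplier maps $f$ to $u(\cdot,s)$, so the maximum principle gives positivity. Suppose that $f$ is unimodal and $0<\phi_0<\pi$. The harmonic function $u(\phi_0-\phi,\cdot)-u(\phi_0+\phi,\cdot)$ on $0<\phi<\pi$ has nonnegative boundary values. Hence it is nonnegative, and $u(\cdot,s)$ is unimodal. The same argument on a half-infinite cylinder applies to the Poisson kernel, whose multiplier is $q^{|n|}$. Finally,
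\[
\hat R(n)=q^{|n|}\,\frac{\sinh((k-1)n\eta)}{\sinh(kn\eta)}.\qedhere
\]
\end{proof}

For a smooth function $f$ on the circle and $\Lambda\in[0,\pi]$, let $f^\Lambda$ be the solution of
\[
f^\Lambda=f+R*(\mathbf 1_{[-\Lambda,\Lambda]}f^\Lambda).
\]
It is given by a Neumann series and is smooth in $(\Lambda,\phi)$. Note that $Z_\Lambda=1^\Lambda$. Also $f^\pi$ has Fourier coefficients $c_n\hat f(n)$, so $V_r^\pi=\sum_{l<k}V_{t^lr}$.

\begin{lem}\label{lem:sigma}
Let $V$ be smooth, even, and strictly decreasing on $[0,\pi]$. Then $\sigma_\xi$ is positive on an arc $|\phi|<\Lambda(\xi)$ and zero elsewhere, and
\[
-\partial_\xi\sigma_\xi=\mathbf 1_{[-\Lambda(\xi),\Lambda(\xi)]}Z_{\Lambda(\xi)}\qquad\text{in }L^2 .
\]
The function $\Lambda$ maps the interval $V^\pi(\pi)/k<\xi<V(0)$ bijectively onto $(0,\pi)$, with inverse $\xi=V^\Lambda(\Lambda)/Z(\Lambda)$. It equals $\pi$ to the left of this interval and $0$ to the right.
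\end{lem}

\begin{proof}
Iterating \eqref{eq:sigma} from $0$ shows that $\sigma_\xi$ is unimodal, and that it is Lipschitz and nonincreasing in $\xi$. So $\varepsilon_\xi=V-\xi+R*\sigma_\xi$ is even, continuous in $\xi$, and strictly decreasing in both $\xi$ and $\phi\in[0,\pi]$. Its positive set is an arc whose half-length $\Lambda(\xi)$ is continuous, and $\varepsilon_\xi=(V-\xi)^{\Lambda(\xi)}$.

We have $\Lambda=0$ exactly when $V\le\xi$, and $\Lambda=\pi$ exactly when $V^\pi-k\xi\ge0$. The function $V^\pi$ is a sum of Poisson averages of $V$, so it is unimodal and its minimum is at $\pi$. In the remaining range, $\varepsilon_\xi(\Lambda)=0$ gives the formula for $\xi$.

The quotient $\rho=(\sigma_\xi-\sigma_{\xi'})/(\xi'-\xi)$ satisfies $\rho=\theta\,(1+R*\rho)$ for a function $0\le\theta\le1$. As $\xi'\to\xi$, the function $\theta$ tends almost everywhere to the indicator of the arc. This gives the derivative.
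\end{proof}

\begin{lem}\label{lem:green}
The function $Z$ increases strictly from $1$ to $k$. With $\varphi_n$ as in \eqref{eq:chi},
\[
\frac1\pi\,G\big((\Lambda,s),(\Lambda',s')\big)=\sum_{n\ge1}\frac n{c_n}\,\varphi_n(\Lambda)\varphi_n(\Lambda')\,e^{-n|s-s'|}.
\]
For $s=s'$ this holds after integration against bounded functions of $\Lambda$ and $\Lambda'$.
\end{lem}

\begin{proof}
Let $R_\pm=R(\cdot\mp\Lambda)^\Lambda$. Differentiating the equation for $f^\Lambda$ in $\Lambda$ and in $\phi$ gives
\begin{align*}
\partial_\Lambda f^\Lambda&=\tfrac1{2\pi}\big(f^\Lambda(\Lambda)R_++f^\Lambda(-\Lambda)R_-\big),\\
\partial_\phi f^\Lambda&=(f')^\Lambda-\tfrac1{2\pi}\big(f^\Lambda(\Lambda)R_+-f^\Lambda(-\Lambda)R_-\big).
\end{align*}
Put $\varkappa(\Lambda)=R_-(\Lambda)/\pi$, which is positive. Adding the two equations at $\phi=\Lambda$ gives
\begin{equation}\label{eq:krein}
\frac d{d\Lambda}f^\Lambda(\Lambda)=(f')^\Lambda(\Lambda)+\varkappa(\Lambda)f^\Lambda(-\Lambda).
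\end{equation}
The pairing $(f_1,f_2)_\Lambda=\int_{-\Lambda}^\Lambda f_1f_2^\Lambda\frac{d\phi}{2\pi}$ is symmetric. With the formula for $\partial_\Lambda f^\Lambda$, this gives
\begin{equation}\label{eq:pairing}
\frac d{d\Lambda}(f_1,f_2)_\Lambda=\frac1{2\pi}\sum_\pm f_1^\Lambda(\pm\Lambda)f_2^\Lambda(\pm\Lambda).
\end{equation}

Let $\mathsf C(\Lambda)$ and $\mathsf S(\Lambda)$ be the values $f^\Lambda(\Lambda)$ for $f=\cos n\phi$ and $f=\sin n\phi$. By \eqref{eq:krein},
\[
Z'=\varkappa Z,\qquad (\mathsf C/Z)'=-n\mathsf S/Z,\qquad(\mathsf SZ)'=n\mathsf CZ .
\]
So $Z$ increases from $Z(0)=1$ to $Z(\pi)=c_0=k$. By \eqref{eq:pairing}, $\varphi_n'=\mathsf CZ/\pi$, and hence $\varphi_n=\mathsf SZ/(\pi n)$. Therefore
\[
-(Z^{-2}\varphi_n')'=n^2Z^{-2}\varphi_n,\qquad\varphi_n(0)=\varphi_n(\pi)=0 .
\]
Using \eqref{eq:pairing} again,
\[
\int_0^\pi Z^{-2}\varphi_n^2\,d\Lambda=\frac{(\sin n\phi,\sin n\phi)_\pi}{\pi n^2}=\frac{c_n}{2\pi n^2}.
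\]

Dividing by $Z$ turns this eigenvalue problem into the Dirichlet problem for $-\partial_\Lambda^2+Z(1/Z)''$ on $[0,\pi]$. Its $n$-th eigenvalue is $n^2+O(1)$. Every $n^2$ is an eigenvalue, so counting shows that there are no others. Thus the $\varphi_n$ form an orthogonal basis of $L^2(Z^{-2}d\Lambda)$. Separation of variables gives
\[
G=\sum_{n\ge1}\frac{2\pi n^2}{c_n}\,\varphi_n(\Lambda)\varphi_n(\Lambda')\,\frac{e^{-n|s-s'|}}{2n}.\qedhere
\]
\end{proof}

\begin{remark}
The covariance of $\Phi/Z$ is $1/\pi$ times the Green function of $-\Delta+Z(1/Z)''$. The potential $Z(1/Z)''$ is not identically zero. Otherwise $1/Z$ would be linear with slope $-(1-1/k)/\pi$, whereas $(1/Z)'(0)=-R(0)/\pi$ and $R(0)>\hat R(0)=1-1/k$. So even after dividing by $Z$, the limit is not the conformally invariant free field of Theorem \ref{thm:classical}.
\end{remark}

\end{document}
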